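\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\Str}{\mathsf{Stretch}}
\newcommand{\NW}{\mathsf{NW}}
\newcommand{\BPTIME}{\mathrm{BPTIME}}
\newcommand{\DTIME}{\mathrm{DTIME}}

\title{Nearly Optimal Pseudorandomness From Deterministic Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that near-maximal hardness against ordinary deterministic circuits can be converted into pseudorandomness with almost no loss. For every $\eps>0$ there is $\delta>0$ such that any truth table of length $N$ and circuit complexity $N^{1-\delta}$ yields a generator that has seed length $(1+\eps)\log N$, fools circuits of size $N^{1-\eps}$, and runs in time $N^{1+\eps}$ given the table. Earlier generators with this seed length needed hardness against nondeterministic circuits (Doron, Moshkovitz, Oh and Zuckerman) or one-way functions (Chen and Tell). The proof is black-box and answers two open problems of Shaltiel and Viola. Its main ingredient is a hash function, built from Ruzsa--Szemer\'edi graphs, that produces a nearly linear number of pseudorandom bits in a single step of a hybrid argument.

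The generator has the following applications.
\begin{enumerate}
\item \textbf{Derandomization in Quadratic Time:} If some language in $\DTIME[2^{(1+\delta)n}]$ requires circuits of size $2^{(1-\delta)n}$ for all large $n$, then $\BPTIME[T]\subseteq\DTIME[T^{2+\eps}]$.
\item \textbf{An Equivalence:} Explicit generators with nearly optimal seed length exist if and only if there are explicit truth tables of near-maximal circuit complexity. On both sides, explicit means printable in nearly quadratic time.
\item \textbf{Smaller Slowdown:} Under stronger worst-case assumptions, still deterministic and non-cryptographic, polynomial time $T$ on inputs of length $n$ can be derandomized in time $n\cdot T^{1+\eps}$. Time $T^{1+\eps}$ suffices for correctness on average.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Derandomization}

How much time must one pay to remove the randomness from an algorithm? Adleman~\cite{Adl} turns a randomized algorithm that runs in time $T$ on inputs of length $n$ into a non-uniform deterministic algorithm that runs in time $O(nT)$. Grossman and Moshkovitz~\cite{GM} avoided the factor $n$ for several problems by combining fast amplification with a union bound over short sketches of the input. They asked for uniform algorithms, for more algorithms that admit such savings, and for pseudorandom generators that profit from sketches.

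The general route to uniform derandomization is to build a pseudorandom generator from a hard function~\cite{NW,IW}. The classical constructions~\cite{IW,STV,SU,Uma} are polynomially wasteful. Even from a truth table of length $N$ and circuit complexity $N^{1-o(1)}$, they obtain only $N^{c}$ pseudorandom bits, for a constant $c$ well below $1$. The resulting simulations are slower than the randomized algorithm by a large polynomial.

Two ways around this loss are known, and each adds an assumption of a different kind. Doron, Moshkovitz, Oh and Zuckerman~\cite{DMOZ} assume hardness against circuits that use both nondeterminism and randomness. Chen and Tell~\cite{CT} assume that one-way functions exist. Shaltiel and Viola~\cite{SV} asked whether hardness against ordinary circuits suffices, and whether a black-box proof with the required parameters can exist at all. Our main theorem answers both questions positively, in the ``for every $\eps$'' formulation used in~\cite{DMOZ,CT}.

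\begin{theorem}\label{t:main}
For every $0<\eps\le 1/4$ there are $0<\delta\le\eps/4$ and a deterministic oracle machine $\Rec$ with the following property. Let $N$ be a large power of two and let $m=\lceil N^{1-\eps}\rceil$. Every $f\in\bits^N$ defines a generator $G^f:\bits^d\to\bits^m$, where $d\le(1+\eps)\log N$, such that:
\begin{enumerate}
\item A single deterministic algorithm, given $f$ and a seed, computes the output of $G^f$ in time $N^{1+\eps}$.
\item Suppose that an arbitrary test $D$ distinguishes $G^f$ from uniform with advantage at least $N^{-\delta}$. Then there is an advice string of length at most $N^{1-2\delta}$ with which $\Rec^D$ computes any requested bit of $f$ in time $N^{1-2\delta}$, using at most $N^{\eps/2}$ queries to $D$.
\item If $f$ has circuit complexity at least $N^{1-\delta}$, then $G^f$ fools circuits of size $m$ with error $N^{-\delta}$.
\end{enumerate}
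\end{theorem}

The proof gives $\delta=\Omega(\eps^4)$. Up to $\eps$, the seed length and output length are the best possible for a black-box proof (see~\cite{SV}), and the run-time is the time needed to write the output.

\subsection{The Hybrid Argument}

The loss in the classical constructions comes from the hybrid argument. One replaces the $m$ output bits by random bits one at a time, and obtains a predictor for the hard function with advantage about $1/m$. Correcting such a predictor in a black-box way takes $\Omega(m)$ calls to it~\cite{SV}, and each call runs a distinguisher of size $m$. To avoid this we replace $m^{1-\beta}$ bits in a single hybrid step, for an arbitrarily small constant $\beta>0$.

Our tool encodes a string $w\in\F_2^c$ as an $n\times n$ matrix $B_w$. For each position $j$ there are fixed matrices $P_j$ and $S_j$ such that
\[
P_j\,B_w\,S_j=w_j\cdot I_b ,
\]
where $I_b$ is the $b\times b$ identity matrix. The generator extends a random $a\in\F_2^n$ by the $b$ bits $P_jB_wa$, for a random $j$.

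The predictor gets as advice a random $a_0$ and the \emph{sketch} $B_wa_0$. Shifting $a_0$ by $S_ju$ shifts the $b$ output bits by $w_ju$. So the predictor picks a random $u$, guesses $w_j$, and computes the shifted output according to its guess. A correct guess produces exactly the distribution of the generator. A wrong guess adds $u$ to the output, which makes all $b$ bits uniform at once. One call to the distinguisher tests the guess, and the same sketch serves all positions $j$.

Two ratios matter. The advice is shorter than $w$ by a factor of about $c/n$, and doubling the length of $a$ takes $n/b$ hybrid steps. For the predictor to contradict hardness, the first ratio must exceed a large power of the second. We achieve this by writing codewords along the induced matchings of a Ruzsa--Szemer\'edi graph.

\subsection{Context}

The table compares constructions that fool general circuits of size $m$. Each starts from an explicit function on $n$ bits with hardness $2^{(1-\delta)n}$.

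\begin{center}
\small
\begin{tabular}{llll}
\hline
 & Hardness against & Further assumption & Seed length\\
\hline
\cite{IW,STV,SU,Uma} & deterministic circuits & none & at least $3\log m$ (see~\cite{SV})\\
\cite{DMOZ} & randomized single-valued & none & $(1+\eps)\log m$\\
 & nondeterministic circuits & & \\
\cite{CT,DHIP} & deterministic circuits & one-way functions & $(1+\eps)\log m$\\
Theorem~\ref{t:main} & deterministic circuits & none & $(1+\eps)\log m$\\
\hline
\end{tabular}
\end{center}

Shaltiel and Viola ruled out two black-box routes to the last row: pseudoentropy generators with a short seed, and amplification of hardness to $1/2+1/m$. We use neither. In particular, we amplify hardness only to $1/2+N^{-\mu}$ for small constants $\mu$.

\subsection{Applications}

Theorem~\ref{t:main} is unconditional. Its applications assume explicit hard functions.

\subsubsection{Derandomization in Quadratic Time}

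\begin{theorem}\label{t:quad}
For every $0<\eps\le1$ there is $\delta>0$ for which the following holds. Suppose that for all large powers of two $N$ one can print, in time $O(N^{2+\delta})$, a truth table of length $N$ and circuit complexity at least $N^{1-\delta}$. Then:
\begin{enumerate}
\item For all large $m$ one can print, in time $m^{2+\eps}$, a list of at most $m^{1+\eps}$ strings of length $m$ that fools circuits of size $m$ with error $m^{-\delta}$.
\item $\BPTIME[T]\subseteq\DTIME[T^{2+\eps}]$ for every time-constructible $T(n)\ge n$, also for promise problems.
\end{enumerate}
\end{theorem}

The hypothesis holds if some language in $\DTIME[2^{(1+\delta)n}]$ requires circuits of size $2^{(1-\delta)n}$ for all large $n$. The exponent $2$ cannot be lowered for all $T$ unless the nondeterministic strong exponential time hypothesis fails~\cite{Wil,DMOZ}.

\subsubsection{An Equivalence}

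The hypothesis of Theorem~\ref{t:quad} is also necessary for generators of this quality.

\begin{theorem}\label{t:equiv}
The following are equivalent:
\begin{enumerate}
\item For every $\delta>0$ there is an algorithm that, for all large powers of two $N$, prints in time $O(N^{2+\delta})$ a truth table of length $N$ and circuit complexity at least $N^{1-\delta}$.
\item For every $\eps>0$ there is an algorithm that, for all large $m$, prints in time $m^{2+\eps}$ a list of at most $m^{1+\eps}$ strings of length $m$ that fools circuits of size $m$ with error $1/10$.
\end{enumerate}
\end{theorem}

\subsubsection{Smaller Slowdown}

To go below quadratic time we use two assumptions. Let $\kappa\ge1$.
\begin{description}
\item[$\mathrm{Batch}(\delta)$:] For all large powers of two $N$, a truth table of length $N$ and circuit complexity at least $N^{1-\delta}$ can be printed in time $O(N^{1+\delta})$.
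\item[$\mathrm{Hierarchy}(\kappa,\delta)$:] There is a language in $\DTIME[2^{\kappa n}]$ such that every deterministic machine with time $2^{(1-\delta)\kappa n}$ and $2^{(1-\delta)n}$ bits of advice fails to decide it at all large input lengths.
\end{description}
Assumptions of both kinds appear in~\cite{CT}.

Following~\cite{GM}, an \emph{oblivious verifier} for a Las Vegas algorithm is a deterministic procedure that sees the input length, a sketch of the input, and a random string $r$. It accepts at least half of all $r$, and it accepts only strings on which the algorithm succeeds. The sketch depends only on the input and may be hard to compute.

\begin{theorem}\label{t:small}
For every $0<\eps\le1$ there is $\delta>0$ such that $\mathrm{Batch}(\delta)$ implies the following for every $T=n^k$, $k\ge1$.
\begin{enumerate}
\item Under $\mathrm{Hierarchy}(k,\delta)$, we have $\BPTIME[T]\subseteq\DTIME[n\cdot T^{1+\eps}]$.
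\item Under $\mathrm{Hierarchy}(\kappa,\delta)$, consider a Las Vegas algorithm and an oblivious verifier for it, both running in time $O(T)$, with sketches of length $s=T^{1/\kappa}$. The problem it solves has a uniform deterministic algorithm that runs in time $O(s\cdot T^{1+\eps})$.
\item Under $\mathrm{Hierarchy}(2/\eps,\delta)$, every language in $\BPTIME[T]$ has a deterministic algorithm that runs in time $O(T^{1+\eps})$ and errs with probability $T^{-\Omega(1)}$ on every input distribution samplable in time $O(T)$.
\end{enumerate}
\end{theorem}

Chen and Tell~\cite{CT} obtained the first conclusion, and an average-case result like the third, using one-way functions. Here $\mathrm{Batch}(\delta)$ takes their place, so for this theorem the two sets of assumptions are not formally comparable. They also showed that the factor $n$ is essentially necessary under a counting version of the nondeterministic strong exponential time hypothesis. The second item addresses the question of~\cite{GM} about sketches, in the case of efficient verifiers.

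\subsection{Previous Work}

Fefferman, Shaltiel, Umans and Viola~\cite{FSUV} avoided the hybrid loss for hard functions with a special property called resamplability, and obtained generators of small stretch. Doron, Moshkovitz, Oh and Zuckerman~\cite{DMOZ2} recently beat the hybrid argument for a restricted class of algorithms, which they call insensitive. Theorem~\ref{t:main} places no structural restriction on either the hard function or the test. Dikstein, Hopkins, Impagliazzo and Pitassi~\cite{DHIP} sharpened the parameters of~\cite{CT} using better codes, and still assume one-way functions.

Several of our ingredients are borrowed. Testing a guess by a shift that preserves the distribution when the guess is right, and randomizes it otherwise, is the idea of Regev's search-to-decision reduction for learning with errors~\cite{Reg}. Graphs made of large induced matchings are due to Ruzsa and Szemer\'edi~\cite{RS}, using Behrend's spheres~\cite{Beh}. They were used to prevent interference on shared channels in~\cite{BLM,AMS}. Disjoint recovery sets in Reed--Muller codes are familiar from batch codes and private information retrieval~\cite{IKOS,FVY}. The plan of composing a generator of large stretch with a Nisan--Wigderson generator of short output is from~\cite{CT}, where the first generator is cryptographic. What is new here is the hash of Section~\ref{s:hash} and the generator of large stretch that we build from it in Section~\ref{s:stretch}.

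\section{Preliminaries}

\subsection{Conventions}

Logarithms are in base $2$, $[n]=\{1,\dots,n\}$, and bits are identified with elements of $\F_2$. Parameters that appear in exponents are rational constants. ``Large'' means larger than a threshold that depends on these constants, and $\tO$ hides polylogarithmic factors.

We write $U$ for a uniform string of the appropriate length. A \emph{test} is a function $D:\bits^m\to\bits$. Its \emph{advantage} against a generator $G$ is
\[
\big|\Pr[D(G(U))=1]-\Pr[D(U)=1]\big|.
\]
If this is at most $\gamma$, then $G$ \emph{fools $D$ with error $\gamma$}. A list fools $D$ if the generator that outputs a uniform entry of the list does.

\subsection{Machines, Advice and Circuits}

Algorithms are multitape Turing machines. Circuits have fan-in two, and their size is the number of gates. A machine that runs in time $S$ on inputs of length at most $S$ has circuits of size $\tO(S)$~\cite{PF}. Conversely, a circuit with at most $S$ inputs and gates can be evaluated from its description in time $\tO(S)$~\cite{Pip}.

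Multitape machines sort in quasi-linear time. Hence a batch of non-adaptive table look-ups takes time quasi-linear in the total size of the batch and the table. The same holds for multiplying a vector by a matrix given as a list of its nonzero entries. We use these facts without comment.

\begin{definition}[Reconstruction]
A deterministic oracle machine \emph{$(S,q)$-reconstructs} a string $f$ from an oracle $D$ if there is an advice string of length at most $S$ such that, given the advice and any index $x$, the machine outputs $f_x$ within $S$ steps and $q$ queries to $D$.
\end{definition}

The advice may depend on $f$ and $D$, and it includes the relevant lengths. Once a query is written, its answer costs one step.

\subsection{Local List Decoding}

Let $Q$ be a power of two, $H\subseteq\F_Q$, and $k\ge2$ a constant. Every function $H^k\to\F_Q$ has a \emph{low degree extension}, a polynomial on $\F_Q^k$ of degree less than $|H|$ in each variable. Interpolating one variable at a time gives all its values in time $\tO(Q^{k+1})$.

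We need the following theorem of Sudan, Trevisan and Vadhan~\cite{STV}. There is an absolute constant $c_0\ge1$ such that, if $W:\F_Q^k\to\F_Q$ agrees with a polynomial $p$ of total degree at most $\Delta$ on a fraction $\rho>c_0\sqrt{\Delta/Q}$ of the points, then some randomized procedure with oracle $W$ computes $p$ at every point with probability at least $2/3$. Its description length and run-time are $\mathrm{poly}(k,\Delta,\log Q,1/\rho)$. The next lemma is their concatenated code, with parameters chosen for nearly linear length.

\begin{lemma}[List decoding]\label{l:code}
For every $0<\tau<1$ there are $0<\mu\le\tau$ with $\mu=\Omega(\tau^2)$, a code $\Enc_\tau$ and an oracle machine such that, for all large $N$ and all $f\in\bits^N$:
\begin{enumerate}
\item The length of $\Enc_\tau(f)$ is a power of two between $N$ and $N^{1+\tau}$ that depends only on $N$. The encoding takes time $N^{1+\tau}$.
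\item The machine $(N^\tau,N^\tau)$-reconstructs $f$ from any word that agrees with $\Enc_\tau(f)$ on at least a $1/2+N^{-\mu}$ fraction of the positions.
\end{enumerate}
\end{lemma}

\begin{proof}
For an integer $k$ to be chosen, set $\mu=1/k^2$, $\gamma=N^{-\mu}$, $|H|=\lceil N^{1/k}\rceil$ and $\Delta=k|H|$. Let $Q$ be the least power of two above $c_0^2\Delta/\gamma^6$. Write $f$ on $H^k$, padded with zeros, and let $p$ be its low degree extension. Encode each value of $p$ by the Hadamard code. The length is $Q^{k+1}=N^{1+O(1/k)}$ and the time is $\tO(Q^{k+1})$.

Consider a word with agreement at least $1/2+\gamma$. For each $z\in\F_Q^k$, list in order the field elements whose Hadamard encoding has agreement at least $1/2+\gamma/2$ with block $z$. By Parseval's identity each list has at most $1/\gamma^2$ elements. By averaging, $p(z)$ is on the list for at least a $\gamma$ fraction of the points. So for some $j$, the function that returns the $j$'th element of the list (or $0$ if there is none) agrees with $p$ on at least a $\gamma^3$ fraction of the points.

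Since $\gamma^3>c_0\sqrt{\Delta/Q}$, the theorem of~\cite{STV} applies to this function. Take the majority of $O(\log N)$ runs of the resulting procedure, and fix coins that work for all $N$ indices. The advice and the time are $Q^{O(1)}=N^{O(1/k)}$, with absolute constants in the exponents. A suitable $k=\Theta(1/\tau)$ proves the lemma.
\end{proof}

\section{Many Bits in One Hybrid Step}\label{s:hash}

In this section we define the hash, show how to predict from a sketch with a single query, and give the construction.

\begin{definition}[Shiftable hash]
An \emph{$(n,b,c)$-shiftable hash} consists of a matrix $B_w\in\F_2^{n\times n}$ for each $w\in\F_2^c$, and matrices $P_j\in\F_2^{b\times n}$ and $S_j\in\F_2^{n\times b}$ for each $j\in[c]$, such that
\begin{equation}\label{e:shift}
P_jB_wS_j=w_j\cdot I_b\qquad\text{for all $w$ and $j$.}
\end{equation}
For $a\in\F_2^n$ we call $B_wa$ the \emph{sketch} of $w$ under $a$.
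\end{definition}

\subsection{Predicting From a Sketch}

The predictor is described in Figure~\ref{f:predict}. It has no access to $w$ other than through the sketch and the test.

\begin{figure}[ht]
\centering
\fbox{\parbox{0.9\textwidth}{
\textsc{Predict}$(D,j,a_0,B_wa_0,u,g)$
\begin{enumerate}
\item Set $a=a_0+S_ju$ and $y=P_j(B_wa_0)+g\cdot u$.
\item If $D(a,y)=1$, return $g$. Otherwise return $1-g$.
\end{enumerate}}}
\caption{Predicting $w_j$ by testing the guess $g\in\F_2$ along the direction $u\in\F_2^b$.}\label{f:predict}
\end{figure}

\begin{lemma}[Prediction]\label{l:predict}
Fix a shiftable hash, $w$, $j$ and a test $D:\F_2^n\times\F_2^b\to\bits$. For independent uniform $a_0,u,g$, \textsc{Predict} returns $w_j$ with probability
\[
\frac12+\frac12\Big(\Pr_a[D(a,P_jB_wa)=1]-\Pr_{a,y}[D(a,y)=1]\Big),
\]
where $a$ and $y$ in this expression are independent and uniform.
\end{lemma}

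\begin{proof}
Since $a_0$ is uniform, the vector $a=a_0+S_ju$ is uniform and independent of $(u,g)$. By~\eqref{e:shift}, $P_jB_wa=P_jB_wa_0+w_ju$. The query is therefore
\[
\big(a,\;P_jB_wa+(g+w_j)u\big).
\]
If $g=w_j$, the query is $(a,P_jB_wa)$, and the output is correct exactly when $D$ accepts. If $g\ne w_j$, the query is uniform on $\F_2^n\times\F_2^b$, and the output is correct exactly when $D$ rejects. Each case has probability $1/2$.
\end{proof}

\subsection{Induced Matchings and Recovery Sets}

The construction uses two known objects. We include proofs in order to have the run-times. A matching in a graph is \emph{induced} if it contains every edge of the graph whose two endpoints it covers.

\begin{lemma}[Induced matchings]\label{l:graph}
For every $\eta>0$, all large $v$ and every positive integer $h\le v^{1-\eta}$, there is a bipartite graph with $v$ vertices on each side whose edge set is a disjoint union of $h$ induced matchings of $h$ edges each. The matchings can be listed in time $\tO(v^2)$.
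\end{lemma}

\begin{proof}
Let $k=\lceil3/\eta\rceil$ and $M=\lfloor v^{1/k}/2\rfloor$. For large $v$ we have $M^{k-2}/k=\Omega(v^{1-2/k})\ge h$. Each side of the graph is a copy of $[2M]^k$, padded with isolated vertices.

The inner product of two vectors of $[M]^k$, over the integers, takes at most $kM^2$ values. Hence there is a set $\Sigma\subseteq[M]^k$ of $h$ vectors that have the same Euclidean norm. For the same reason, for each $\sigma\in\Sigma$ there is a set $J_\sigma\subseteq[M]^k$ of $h$ vectors that have the same inner product with $\sigma$. These sets can be found by sorting, in total time $\tO(v^2)$.

The matching of $\sigma$ joins the left vertex $x+\sigma$ to the right vertex $x$, for every $x\in J_\sigma$. An edge determines $\sigma$, so the matchings are disjoint. Suppose that an edge from the matching of $\sigma'$ joins $x+\sigma$ to $x'$, where $x,x'\in J_\sigma$. Then $\sigma'=\sigma+x-x'$, so $\langle\sigma,\sigma'\rangle=\|\sigma\|^2=\|\sigma'\|^2$. This gives $\|\sigma-\sigma'\|^2=0$, and the edge belongs to the matching of $\sigma$.
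\end{proof}

\begin{lemma}[Disjoint recovery sets]\label{l:recovery}
For every $0<\eta\le1$, all large $\lambda$ and every positive integer $b\le\lambda^{1-\eta}$, there is a map $C:\F_2^b\to\F_2^\lambda$ with the following property. For each $x\in[b]$ there are pairwise disjoint sets $A_{x,1},\dots,A_{x,b}\subseteq[\lambda]$ such that
\[
\sum_{z\in A_{x,r}}C(w)_z=w_x\qquad\text{for all $w\in\F_2^b$ and $r\in[b]$.}
\]
Computing $C(w)$, and listing the sets for a given $x$, each take time $O(\lambda^{1+\eta})$.
\end{lemma}

\begin{proof}
Let $k=\lceil2/\eta\rceil$, let $Q$ be the largest power of two with $Q^k\le\lambda$, and let $H\subseteq\F_Q$ have size $\lfloor Q/k\rfloor$. For large $\lambda$, both $|H|^k=\Omega(\lambda)$ and $Q^{k-1}=\Omega(\lambda^{1-\eta/2})$ are at least $b$. Identify $[b]$ with a subset of $H^k$, and $\F_Q^k$ with a subset of $[\lambda]$.

Let $p_w$ be the low degree extension of $w$ padded with zeros. Its total degree is at most $k(|H|-1)\le Q-2$. Fix an $\F_2$-linear map $\phi:\F_Q\to\F_2$ with $\phi(1)=1$. Set $C(w)_z=\phi(p_w(z))$ for $z\in\F_Q^k$, and set the other coordinates to zero. This takes time $\tO(Q^{k+1})\le\tO(\lambda^{1+\eta/2})$.

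A univariate polynomial of degree at most $Q-2$ sums to zero over $\F_Q$. As the characteristic is two, $p_w(x)$ equals the sum of $p_w$ over the other points of any line through $x$. There are at least $Q^{k-1}$ such lines, and they are disjoint outside $x$. Take $b$ of them and remove $x$ to get the sets $A_{x,r}$. Applying $\phi$ gives the required identity. The sets can be listed in time $\tO(\lambda)$.
\end{proof}

\subsection{A Shiftable Hash}

\begin{lemma}[Construction]\label{l:hash}
For every $\eta>0$ the following holds for all large powers of two $v$. If $n\ge v$ and $t$ are powers of two with $n^\eta\le t\le v^{1/3}$, then there is an $(n,b,c)$-shiftable hash with
\[
b=n/t^2\qquad\text{and}\qquad c=nv/t^3.
\]
Multiplying a vector by $B_w$ (given $w$), or by $P_j$ or $S_j$ (given $j$), takes time $\tO(nv)$.
\end{lemma}

\begin{proof}
Let $h=v/t$ and $\lambda=n/t$. Then $h\le v^{1-\eta}$, $\lambda\ge v^{2/3}$ is large, $b=\lambda/t\le\lambda^{1-\eta}$, and $c=hb$.

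Take $n/v$ disjoint copies of the graph of Lemma~\ref{l:graph}, and merge corresponding matchings. The resulting graph has $n$ vertices on each side and consists of $h$ disjoint induced matchings of $\lambda$ edges each. For $\sigma\in[h]$ and $z\in[\lambda]$, let $i(\sigma,z)$ and $o(\sigma,z)$ be the left and right endpoints of the $z$'th edge of matching $\sigma$. Let $C$ and $A_{x,r}$ be as in Lemma~\ref{l:recovery}.

Write $w=(w^1,\dots,w^h)$ with $w^\sigma\in\F_2^b$. A position $j$ is a pair $(\sigma,x)$, and $w_j=w^\sigma_x$. Place the codeword of $w^\sigma$ on matching $\sigma$:
\[
B_w[\,o(\sigma,z),\,i(\sigma,z)\,]=C(w^\sigma)_z\qquad(\sigma\in[h],\ z\in[\lambda]).
\]
For $j=(\sigma,x)$ set
\[
P_j[\,r,\,o(\sigma,z)\,]=S_j[\,i(\sigma,z),\,r\,]=1\qquad(r\in[b],\ z\in A_{x,r}).
\]
All other entries of the three matrices are zero.

Since matching $\sigma$ is induced, $B_w[o(\sigma,z),i(\sigma,z')]=0$ whenever $z\ne z'$. Hence
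\[
(P_jB_wS_j)[r,r']=\sum_{z\in A_{x,r}}\ \sum_{z'\in A_{x,r'}}B_w[o(\sigma,z),i(\sigma,z')]
=\sum_{z\in A_{x,r}\cap A_{x,r'}}C(w^\sigma)_z .
\]
The last sum is empty if $r\neq r'$ and equals $w^\sigma_x$ if $r=r'$. This proves~\eqref{e:shift}.

The graph has $h\lambda\le nv$ edges and is listed in time $\tO(nv)$. Each of the $h\le v$ codewords takes time $O(\lambda^{1+\eta})=O(\lambda t)=O(n)$. So the nonzero entries of each matrix can be listed in time $\tO(nv)$.
\end{proof}

The two ratios from the introduction are $c/n=v/t^3$ and $n/b=t^2$. When $n$ is polynomial in $v$, the lemma lets $t$ be an arbitrarily small power of $v$.

\section{Stretching by Repeated Hashing}\label{s:stretch}

In this section we use a table $F$ of length $L$ to stretch a seed of length $L^{4\alpha}$ to nearly $L$ bits. A distinguisher yields a predictor for $F$ whose advantage is smaller by a factor of only $L^\beta$. Crucially, $\beta$ can be chosen after $\alpha$ and can be arbitrarily small.

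\begin{theorem}[Stretching]\label{t:stretch}
For all $0<\beta\le\alpha\le1/100$ there are a generator $\Str$ and an oracle machine such that, for all large $L=2^\ell$ and all $F\in\bits^L$:
\begin{enumerate}
\item $\Str^F$ has seed length at most $L^{4\alpha}$ and output length at least $L^{1-7\alpha}$. Given $F$ and a seed, it runs in time $L^{1+\alpha}$.
\item If a test $D$ has advantage $\gamma\ge0$ against $\Str^F$, then the machine $(L^{1-\alpha},1)$-reconstructs from $D$ a string that agrees with $F$ on at least a $1/2+\gamma L^{-\beta}$ fraction of the positions.
\end{enumerate}
\end{theorem}

Set
\[
v=2^{\lceil3\alpha\ell\rceil},\qquad t=2^{\lfloor\beta\ell/4\rfloor},\qquad m=2^{\lfloor(1-6\alpha)\ell\rfloor}.
\]
The \emph{scales} are $n=v,2v,4v,\dots,m/2$. For large $L$ every scale satisfies $n^{\beta/5}\le t\le v^{1/3}$. So Lemma~\ref{l:hash} gives an $(n,n/t^2,c_n)$-shiftable hash, where $c_n=nv/t^3$. The number $c_n$ is a power of two and $c_n\le mv\le2L^{1-3\alpha}$, so it divides $L$.

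At scale $n$ we cut $F$ into consecutive \emph{chunks} of length $c_n$. A \emph{pointer} $p\in[L]$ then specifies a chunk $w$ and a position $j\in[c_n]$ with $w_j=F_p$. The generator, described in Figure~\ref{f:stretch}, performs $t^2$ steps at each scale and uses a fresh pointer in each step. The total number of steps is
\[
R=t^2\log(m/v)\le\ell L^{\beta/2}.
\]

\begin{figure}[ht]
\centering
\fbox{\parbox{0.9\textwidth}{
$\Str^F(z,p_1,\dots,p_R)$, where $z\in\bits^v$ and $p_1,\dots,p_R\in[L]$
\begin{enumerate}
\item For $n=v,2v,\dots,m/2$, repeat the following step $t^2$ times, with the hash of scale $n$:
\begin{enumerate}
\item Let $w$ and $j$ be the chunk and position specified by the next pointer.
\item Let $a$ be the first $n$ bits of $z$. Append $P_jB_wa$ to $z$.
\end{enumerate}
\item Return $z$.
\end{enumerate}}}
\caption{The stretching generator. The steps at scale $n$ extend $z$ from length $n$ to length $2n$.}\label{f:stretch}
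\end{figure}

\begin{proof}[Proof of Theorem~\ref{t:stretch}]
The seed has $v+R\ell\le L^{4\alpha}$ bits and the output has $m\ge L^{1-7\alpha}$ bits. Fetching a chunk takes time $\tO(L)$, and the rest of a step takes time $\tO(mv)=\tO(L^{1-3\alpha})$. The total is $\tO(RL)\le L^{1+\alpha}$. This proves the first item.

\emph{Choosing a step.} Let $Z_i$ be the output on a uniform seed when each of the first $i$ steps appends fresh uniform bits instead of a hash value. Then $Z_0=\Str^F(U)$ and $Z_R$ is uniform. After complementing $D$ if necessary, there is an $i\in[R]$ with
\[
\Pr[D(Z_{i-1})=1]-\Pr[D(Z_i)=1]\ge\gamma/R .
\]
Let $n$ be the scale of step $i$. In both experiments the string before step $i$ is uniform and independent of $p_i,\dots,p_R$. Write it as $(a,a')$ with $|a|=n$. By averaging, fix $a'$ and $p_{i+1},\dots,p_R$ so that the inequality still holds.

Let $D'(a,y)$ be the test that runs steps $i+1,\dots,R$ on the string $(a,a',y)$ and applies $D$ to the result. Writing $(w,j)$ for the chunk and position of a uniform pointer $p$ at scale $n$, we have
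\[
\mathop{\mathbf E}_{p}\Big[\Pr_a[D'(a,P_jB_wa)=1]-\Pr_{a,y}[D'(a,y)=1]\Big]\ge\gamma/R .
\]

\emph{Predicting.} On input $p$, run \textsc{Predict}$(D',j,a_0,B_wa_0,u,g)$. By Lemma~\ref{l:predict}, this returns $F_p$ with probability at least $1/2+\gamma/(2R)$ over uniform $p,a_0,u,g$. Fix one triple $(a_0,u,g)$, common to all $p$, that achieves this probability over $p$. Since $2R\le L^\beta$, the agreement with $F$ is as claimed. The predictor makes one query to $D$.

\emph{Advice and time.} The advice has three parts.
\begin{itemize}
\item The values $\ell,i,a',a_0,u,g$, and whether $D$ was complemented. These take $O(m)$ bits.
\item The pointers $p_{i+1},\dots,p_R$ and the chunks they specify at their own scales. These take at most $R(\ell+mv)=\tO(L^{1-3\alpha+\beta/2})$ bits.
\item The sketch $B_wa_0$ of every chunk $w$ at scale $n$. These take $(L/c_n)\cdot n=Lt^3/v\le L^{1-3\alpha+3\beta/4}$ bits.
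\end{itemize}
As $\beta\le\alpha$, the total is $O(L^{1-2\alpha})$. The machine scans the advice for the relevant sketch, multiplies by $S_j$ and $P_j$, and runs at most $R$ steps on the stored chunks. This takes time $\tO(L^{1-2\alpha}+Rmv)\le L^{1-\alpha}$.
\end{proof}

\section{A Generator With Nearly Optimal Seed}\label{s:gen}

In this section we prove Theorem~\ref{t:main}. The seed of $\Str$ is short enough that we can produce it by the Nisan--Wigderson generator and pay the usual hybrid loss.

\subsection{A Generator With Short Output}

The next lemma is essentially from~\cite{CT}, building on~\cite{NW,STV,RRV}.

\begin{lemma}[Short output]\label{l:nw}
Let $0<\tau\le1/100$, and let $\mu$ be as in Lemma~\ref{l:code}. There are a generator $\NW$ and an oracle machine such that, for all large $N$ and all $f\in\bits^N$:
\begin{enumerate}
\item $\NW^f$ has seed length at most $(1+18\tau)\log N$ and output length $s=\lfloor N^{\mu/2}\rfloor$. Given $f$ and a seed, it runs in time $N^{1+2\tau}$.
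\item The machine $(N^{1-\tau},N^\tau)$-reconstructs $f$ from any test with advantage at least $N^{-\mu/2}$ against $\NW^f$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $\Enc_\tau(f)$ as a function $F:\bits^\ell\to\bits$, and let $e=\lceil16\tau\log N\rceil\le\ell$. Greedily choose $c_1,\dots,c_s\in\bits^e$ at pairwise Hamming distance at least $e/4$. This is possible because a ball of radius $e/4$ has at most $2^{0.82e}$ points and $2^{0.18e}\ge s$. It takes time $\tO(s2^e)\le N$.

A seed consists of $x\in\bits^{\ell-e}$ and $e$ pairs of bits. Let $z_i\in\bits^e$ take from each pair the bit indicated by the corresponding coordinate of $c_i$. The $i$'th output is $F(x,z_i)$. The seed has $\ell+e$ bits, and the first item follows.

Let $D$ have advantage at least $N^{-\mu/2}$. By Yao's hybrid argument~\cite{Yao}, for some $i$ the $i$'th output can be predicted from the earlier ones, using one query to $D$, with probability at least $1/2+N^{-\mu/2}/s\ge1/2+N^{-\mu}$. Fix the coins of the predictor and the seed bits outside $(x,z_i)$ so as to preserve this probability. Every earlier output now depends on at most $\ell-e/4$ of the $\ell$ bits of $(x,z_i)$. The tables of these functions have total length at most
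\[
s\cdot2^{\ell-e/4}\le N^{\tau/2}\cdot N^{1+\tau}\cdot N^{-4\tau}=N^{1-5\tau/2}.
\]
Give these tables, the strings $c_1,\dots,c_s$ and the fixed choices as advice. We can then compute any entry of a word that has agreement at least $1/2+N^{-\mu}$ with $F$, in time $\tO(N^{1-5\tau/2})$ and with one query. Running the machine of Lemma~\ref{l:code} on this word takes time $\tO(N^{1-3\tau/2})$ and at most $N^\tau$ queries.
\end{proof}

\subsection{Composing the Two Generators}

When we compose the two generators, the test that $\NW^f$ must fool includes $\Str$ and its table. That table must therefore be much shorter than the circuit complexity of $f$. To arrange this we give $\Str$ only one \emph{page} of an encoding of $f$, chosen by the seed.

Given $\eps$, choose constants in the following order, where $\mu(\cdot)$ is the parameter from Lemma~\ref{l:code}:
\[
\tau=\frac{\eps}{30},\quad \mu=\mu(\tau),\quad \alpha=\frac\mu8,\quad \tau'=\frac\alpha8,\quad \mu'=\mu(\tau'),\quad \beta=\frac{\mu'}2,\quad \delta=\frac{\mu'}4 .
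\]
Then $\beta\le\alpha\le\tau\le1/100$, $\delta\le\eps/4$, and $\delta=\Omega(\eps^4)$. Let $L=2^{\lfloor(1-4\tau)\log N\rfloor}$, and note that $L\ge\sqrt N$. We use $\NW$ with parameter $\tau$, and $\Str$ with parameters $\alpha,\beta$ on tables of length $L$. The generator is described in Figure~\ref{f:gen}.

\begin{figure}[ht]
\centering
\fbox{\parbox{0.9\textwidth}{
$G^f(\pi,y)$
\begin{enumerate}
\item Compute $F=\Enc_{\tau'}(f)$ and cut it into pages $F^{(1)},F^{(2)},\dots$ of length $L$.
\item Let $z$ be the prefix of $\NW^f(y)$ whose length is the seed length of $\Str$.
\item Return the first $\lceil N^{1-\eps}\rceil$ bits of $\Str^{F^{(\pi)}}(z)$.
\end{enumerate}}}
\caption{The final generator. Its seed is a page number $\pi$ and a seed $y$ for $\NW$.}\label{f:gen}
\end{figure}

\begin{lemma}\label{l:params}
$G^f$ is well defined, has seed length at most $(1+\eps)\log N$, and runs in time $N^{1+\eps}$.
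\end{lemma}

\begin{proof}
The seed length of $\Str$ is at most $L^{4\alpha}\le N^{\mu/2}$, so $\NW^f$ supplies enough bits. The output length of $\Str$ is at least $L^{1-7\alpha}\ge N^{1-5\tau}$, which is more than we need.

The number of pages is a power of two and is at most $2N^{4\tau+\tau'}\le N^{5\tau}$. So the seed length is at most $(1+23\tau)\log N$. The time is $\tO(N^{1+\tau'}+N^{1+2\tau}+L^{1+\alpha})\le N^{1+\eps}$.
\end{proof}

\begin{lemma}\label{l:rec}
There is an oracle machine $\Rec$ that $(N^{1-\tau'},N^\tau)$-reconstructs $f$ from any test $D$ with advantage at least $N^{-\delta}$ against $G^f$.
\end{lemma}

\begin{proof}
Regard $D$ as a test on the whole output of $\Str$ that ignores the extra bits. Let $Y=\Str^{F^{(\pi)}}(U)$ for a uniform page $\pi$. Since $N^{-\delta}/2\ge N^{-\mu'/2}$, the test $D$ distinguishes $Y$ with advantage at least $N^{-\mu'/2}$ either from $U$ or from $G^f(U)$. One bit of advice tells $\Rec$ which case holds.

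\emph{Case 1: $D$ distinguishes $Y$ from $U$.} Let $\gamma_\pi$ be the advantage of $D$ against $\Str^{F^{(\pi)}}$. The average of $\gamma_\pi$ is at least $N^{-\mu'/2}$. Apply Theorem~\ref{t:stretch} to every page, and concatenate the resulting strings into a word $W$. Its agreement with $F$ is at least
\[
\tfrac12+N^{-\mu'/2}L^{-\beta}\ \ge\ \tfrac12+N^{-\mu'}.
\]
The advice strings for all pages have total length at most
\[
\frac{|F|}{L}\cdot L^{1-\alpha}\ \le\ N^{1+\tau'-\alpha/2}\ =\ N^{1-3\tau'}.
\]
So any entry of $W$ can be computed in time $\tO(N^{1-3\tau'})$ with one query to $D$. Run the machine of Lemma~\ref{l:code}, with parameter $\tau'$, on $W$. This computes any bit of $f$ with advice and time $\tO(N^{1-2\tau'})$, and at most $N^{\tau'}$ queries.

\emph{Case 2: $D$ distinguishes $Y$ from $G^f(U)$.} By averaging, there is a page $\pi$ for which the test $D'(z)=D(\Str^{F^{(\pi)}}(z))$ has advantage at least $N^{-\mu'/2}\ge N^{-\mu/2}$ against $\NW^f$. Put the page $F^{(\pi)}$ in the advice. A query to $D'$ then costs one query to $D$ and time $O(L^{1+\alpha})=O(N^{1-3\tau})$. By Lemma~\ref{l:nw}, we compute any bit of $f$ with advice $O(N^{1-\tau}+L)$, in time $O(N^{1-\tau}+N^\tau N^{1-3\tau})$, and with at most $N^\tau$ queries.

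In both cases the advice and the time are at most $N^{1-\tau'}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The first item is Lemma~\ref{l:params}. The second follows from Lemma~\ref{l:rec}, since $2\delta\le\tau'$ and $\tau\le\eps/2$.

For the third, suppose that a circuit $D$ of size $m$ has advantage more than $N^{-\delta}$. Add its description to the advice of $\Rec$, and answer each query by evaluating it in time $\tO(m)$. The resulting machine has no oracle. Its advice and time are
\[
\tO\big(N^{1-2\delta}+N^{\eps/2}m\big)=\tO(N^{1-2\delta}),
\]
because $\delta\le\eps/4$. Converting it to a circuit and fixing the advice gives a circuit for $f$ of size $\tO(N^{1-2\delta})$. This is less than $N^{1-\delta}$ for large $N$.
\end{proof}

\section{Derandomization in Quadratic Time}

In this section we run the generator on all seeds, and then prove the converse.

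\begin{proof}[Proof of Theorem~\ref{t:quad}]
Apply Theorem~\ref{t:main} with $\theta=\eps/8$ in place of $\eps$, and take the resulting $\delta$. Given $m$, let $N$ be the least power of two that is at least $m^{1+2\theta}$, so that $N^{1-\theta}\ge m$. Print a hard table $f$ of length $N$, and list the first $m$ bits of $G^f$ on every seed.

The list has at most $N^{1+\theta}\le m^{1+4\theta}$ entries and is computed in time $O(N^{2+\delta}+N^{2+2\theta})\le m^{2+7\theta}$. It fools circuits of size $m$ with error $N^{-\delta}\le m^{-\delta}$. This proves the first item.

On a fixed input, a randomized algorithm with run-time $O(T)$ is a circuit of size $m=\tO(T)$ in its random bits. Run the algorithm on each string of the list and return the majority answer. This is correct for all large input lengths and takes time $\tO(T^{2+7\theta})\le T^{2+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:equiv}]
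The first statement implies the second by Theorem~\ref{t:quad}. The converse is the standard argument of~\cite{ISW}. Given $\delta$, let $\eps=\delta/2$. For $N=2^n$, print the list for
\[
m=\big\lfloor(N/2)^{1/(1+\eps)}\big\rfloor\ \ge\ N^{1-\delta}.
\]
Set $f_x=1$ exactly when $x\in\bits^n$ is a prefix of a string in the list. The table $f$ is computed in time $\tO(m^{2+\eps}+N)=\tO(N^2)$. The test that applies $f$ to the first $n$ bits accepts the entire list. It accepts at most half of all strings, since the list has at most $N/2$ entries. Hence $f$ has no circuit of size $m$.
\end{proof}

\section{Derandomization With Smaller Slowdown}

In this section we prove Theorem~\ref{t:small} by using Theorem~\ref{t:main} twice, following the composition in~\cite{CT}. The first use reduces the number of random bits to $O(\log T)$. The second selects a short list of values for these bits. Throughout, $\theta=\eps/50$, the generator $G$ and the constant $\delta\le\theta/4$ come from Theorem~\ref{t:main} with parameter $\theta$, and we assume $\mathrm{Batch}(\delta)$.

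\subsection{Reducing the Randomness}

\begin{lemma}\label{l:few}
For all large $S$ there is a generator $\Gamma_S:\bits^{O(\log S)}\to\bits^S$ that fools circuits of size $S^{1+\theta/2}$ with error $S^{-\delta}$. It is computable from $S$ and the seed in time $S^{1+4\theta}$.
\end{lemma}

\begin{proof}
Let $N$ be the least power of two that is at least $S^{1+2\theta}$. Print a hard table $f$ of length $N$ and output the first $S$ bits of $G^f$. We have $N^{1-\theta}\ge S^{1+\theta/2}$, and the time is $O(N^{1+\theta})\le S^{1+4\theta}$.
\end{proof}

\begin{lemma}\label{l:list}
Assume $\mathrm{Hierarchy}(\kappa,\delta)$. One can print, in time $O(S^{1+1/\kappa+20\theta})$, a list $Z_S$ of at most $S^{1/\kappa+10\theta}$ seeds for $\Gamma_S$ with the following property. Fix any machine that runs in time $O(S^{1+4\theta})$ with $O(S^{1/\kappa})$ bits of advice. For all large $S$ and every advice string, $Z_S$ fools the test computed by the machine with error $S^{-\delta/\kappa}$.
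\end{lemma}

\begin{proof}
Let $N$ be the least power of two that is at least $S^{(1+8\theta)/\kappa}$. Let $f$ be the truth table of the hard language on inputs of length $\log N$. It is printed in time $O(N^{1+\kappa})=O(S^{1+1/\kappa+16\theta})$. The list $Z_S$ consists of the outputs of $G^f$ on all seeds, cut to the seed length of $\Gamma_S$. There are at most $N^{1+\theta}\le S^{1/\kappa+10\theta}$ of them, and each takes time $N^{1+\theta}\le S^{1+10\theta}$.

Suppose that some machine violates the property for infinitely many $S$. For each such $S$, use it to answer the queries of $\Rec$. Since $N\le S^2$, this computes any bit of $f$ in time
\[
O\big(N^{1-2\delta}+N^{\theta/2}S^{1+4\theta}\big)=O\big(N^{1-2\delta}+S^{1+5\theta}\big),
\]
with $O(N^{1-2\delta}+S^{1/\kappa})$ bits of advice. As $(1+8\theta)(1-\delta)\ge1+7\theta$, we have $N^{1-\delta}\ge S^{(1+7\theta)/\kappa}$. So for large $S$ the time is below $N^{(1-\delta)\kappa}$ and the advice is shorter than $N^{1-\delta}$. This happens for infinitely many $N$, contradicting $\mathrm{Hierarchy}(\kappa,\delta)$.
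\end{proof}

\subsection{The Deterministic Algorithms}

\begin{proof}[Proof of Theorem~\ref{t:small}]
Let $S=\lceil T\rceil\cdot\lceil\log T\rceil^2$, $\Gamma=\Gamma_S$ and $Z=Z_S$. In each case the deterministic algorithm runs a randomized algorithm $A$ on its input $x$ with the random string $\Gamma(z)$, for every $z\in Z$. This takes time
\[
\tO(T^{1+1/\kappa+20\theta})\le T^{1+1/\kappa+\eps/2}.
\]
It remains to prove correctness for large $n$.

\emph{Item 1.} Take $\kappa=k$ and return the majority answer. By Lemma~\ref{l:few}, $\Gamma$ fools the test $r\mapsto A(x;r)$. The test $z\mapsto A(x;\Gamma(z))$ takes time $O(S^{1+4\theta})$ with $x$ as advice, and $|x|\le S^{1/k}$. By Lemma~\ref{l:list}, $Z$ fools it. Both errors tend to zero, so the majority is correct.

\emph{Item 2.} Return the output of any run that does not report failure. Apply the argument of Item 1 to the verifier, with $n$ and the sketch of $x$ as advice. The verifier accepts $\Gamma(z)$ for at least a $1/2-o(1)$ fraction of $z\in Z$, and $A$ succeeds on each such string. The sketch appears only in the analysis and is never computed.

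\emph{Item 3.} Take $\kappa=2/\eps$. Let $A$ decide the language with error at most $1/T$ in time $O(T\log T)$, and return the majority answer over $Z$. Fix a sampler, and let $p$ be the probability that this answer is wrong on a sampled input.

Define a test $D(r,\rho)$ on two strings of length $S$. It uses disjoint parts of $\rho$ to sample an input $x$ and a random string $r'$, and it accepts if $A(x;r)\ne A(x;r')$. If $r$ and $\rho$ are uniform, it accepts with probability at most $2/T$. If $r=\Gamma(z)$ for a uniform $z\in Z$ and $\rho$ is uniform, it accepts with probability at least $p/2-1/T$.

Consider the following distributions of $(r,\rho)$, each with independent components:
\[
(\Gamma(Z),U),\quad(\Gamma(Z),\Gamma(U)),\quad(\Gamma(U),\Gamma(U)),\quad(U,\Gamma(U)),\quad(U,U).
\]
Fixing either argument of $D$ leaves a circuit of size $\tO(S)$. So by Lemma~\ref{l:few}, the first, third and fourth transitions each change the acceptance probability by at most $S^{-\delta}$. For the second, fix the seed of the second component and give it, together with $n$, as $O(\log S)$ bits of advice. Lemma~\ref{l:list} bounds the change by $S^{-\delta/\kappa}$. Therefore
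\[
p/2\le 3/T+3S^{-\delta}+S^{-\delta/\kappa}=T^{-\Omega(1)}.\qedhere
\]
\end{proof}

\section{Open Problems}

\begin{itemize}
\item Theorem~\ref{t:main} needs near-maximal hardness. Does a table of circuit complexity $s=N^c$, for a small constant $c$, give $s^{1-\eps}$ pseudorandom bits from a seed of length $(1+\eps)\log N$?
\item Can $\delta$ be linear in $\eps$? Our polynomial loss comes only from the two uses of Lemma~\ref{l:code}, and the codes of~\cite{DHIP} are a natural replacement.
\item Can $\mathrm{Batch}(\delta)$ be removed from Theorem~\ref{t:small}?
\item The oblivious verifiers constructed in~\cite{GM} run in exponential time. Can such verifiers also be used to shorten the seed of an explicit generator?
\end{itemize}

\end{document}
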